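\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\rL}{\mathbf L}
\newcommand{\Eo}{\mathsf E_0}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\ZF}{\mathbf{ZF}}
\newcommand{\DC}{\mathbf{DC}}
\newcommand{\PPR}{\mathbf{PP}(\RR)}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
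\DeclareMathOperator{\link}{link}

\begin{document}

\title[The partition principle for the reals]
{A model of the partition principle for the reals with no Vitali set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 03E25, 03E35; Secondary 03E15, 03E45}
\keywords{Forcing, equivalence relations, partition principle,
Vitali set, ordinal definability}

\begin{abstract}
We construct a CCC extension of $\rL$ in which every projective
equivalence relation is projectively reducible to equality, but no Vitali
set and no free ultrafilter on $\omega$ is real-ordinal definable.
Its $\rL(\RR)$ satisfies $\ZF+\DC$ and ``every quotient of $\RR$ injects
into $\RR$'', and contains neither of these objects.
The same forcing confirms a conjecture of Magidor and V\"a\"an\"anen on
the continuum of the inner model $C^2(\omega)$.
\end{abstract}

\maketitle

\section{Introduction}

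Let the \emph{partition principle for the reals}, $\PPR$, be the statement
that the set of parts of any partition of $\RR$ admits an injection into
$\RR$. By Sierpi\'nski \cite{sie} it yields a non-measurable set; see also
\cite{tw}. The obvious way to get such an injection is to choose a point
in each part. Whether some choice of this kind is implicit in $\PPR$ is
the real-line case of the classical question whether the Partition
Principle implies the axiom of choice \cite{bm}. The general question has
recently been answered in the negative \cite{oai}. However, the transitive
models built there have the same reals as the ground model, so their reals
are wellorderable.

Two known results come close to the real-line case. Larson and Zapletal
\cite{lz} obtain models of $\ZF+\DC$ in which particular Borel quotients,
such as the Vitali quotient, inject into $\RR$ although there is no Vitali
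set. These models have no uncountable wellorderable set of reals, and
since $\RR$ maps onto $\omega_1$, they violate $\PPR$. Schilhan \cite{sch}
proved that every analytic equivalence relation has a
$\boldsymbol\Delta^1_2$ transversal in the iterated Sacks extension of
$\rL$, where the reals have no definable wellordering. Here only analytic
relations are covered, and the injections do come from choices.

This leaves the question whether $\ZF+\DC+\PPR$ proves that $\RR$ is
wellorderable, or at least that there is a Vitali set or a free
ultrafilter on $\omega$. We answer all three in the negative, without
large cardinals. Below, ROD means definable from a real and ordinals, and
\emph{analytical} means lightface projective.

\begin{theorem}\label{mt}
There is a CCC generic extension of\/ $\rL$ in which the following holds.
\begin{enumerate}
\item[(i)] For every equivalence relation $E\in\rL(\RR)$ on the reals there
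is a map $f\in\rL(\RR)$ from reals to reals such that
$x\mathrel{E}y\Longleftrightarrow f(x)=f(y)$. If $E$ is projective, or
analytical, then so is $f$.
\item[(ii)] There is no ROD Vitali set and no ROD free ultrafilter on
$\omega$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{mc}
If\/ $\ZF$ is consistent, then so is $\ZF+\DC+\PPR$ together with the
non-existence of Vitali sets, Hamel bases, free ultrafilters on $\omega$,
and wellorderings of\/ $\RR$.
\end{corollary}

Our tool comes from the construction of a Groszek--Laver pair of $\Eo$
classes by Golshani, Kanovei and Lyubetsky \cite{gkl}. They take an
$\Eo$-invariant version (see \cite{kl}) of Jensen's forcing \cite{jen} and
form its \emph{conditional product}, whose conditions are pairs of trees
that differ by a finite flip. The generic reals in the extension then make
up exactly two $\Eo$ classes. We confine the flips to a prescribed infinite
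set of digits, so that this set can be read off from the two classes.
Linking one generic real to many others in this way, we write any given
real into an analytical set. We use this to make generic names for sets of
reals definable, and the names give (i). The forcing never has to
wellorder the reals that it writes, and this gives (ii).

Coding by the presence or absence of generic reals goes back to Harrington
\cite{har}. Passing to a part of a definable system of Jensen reals is the
method of \cite{fgk}. The ultrafilter argument descends from Feferman's
\cite{fef}.

The paper proceeds as follows. Section~\ref{blo} introduces the closed
sets that replace the trees of \cite{gkl}, and Section~\ref{cop} defines
the conditional product. Sections~\ref{nam}--\ref{jfor} carry out the
Jensen-type construction, whose outcome is Theorem~\ref{only}: there are
no generic reals except the intended ones. Section~\ref{cod} turns this
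into a coding theorem for iterations. The model is defined in
Section~\ref{mod}, where we prove (i), and (ii) is proved in
Section~\ref{nov}. In Section~\ref{konk} we deduce a conjecture of Magidor
and V\"a\"an\"anen \cite{mv} from the coding theorem and discuss what
remains open.

\section{Block sets}\label{blo}

Reals are subsets of $\omega$, identified with their characteristic
functions, except where Vitali sets and Hamel bases are concerned. A number
$l$ is the set $\{0,\dots,l-1\}$. We write $x\mathrel{\Eo}y$ if $x\sd y$ is
finite, and $[x]$, $[C]$ denote $\Eo$-saturations. Fix a recursive
partition of $\omega$ into infinite sets $J_i$, $i<\omega$, called
\emph{columns}.

A \emph{block set} is given by numbers $0=l_0<l_1<\dots$, its \emph{cuts},
and by families $B_k$ of subsets of $[l_k,l_{k+1})$, its \emph{blocks},
each of which contains $\varnothing$. We use the same letter for this
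system and for the closed set
\[
C=\{x\subseteq\omega: x\cap[l_k,l_{k+1})\in B_k\text{ for all }k\}.
\]
Thus $B_k\subseteq C$, and $x\in[C]$ iff $x\cap[l_k,l_{k+1})\in B_k$ for
all but finitely many $k$. Clearly
\begin{equation}\label{glue}
\text{if $l$ is a cut and $x,y\in C$, then }(x\cap l)\cup(y\setminus l)\in C.
\end{equation}

Let $\vec C=\ang{C_\xi}_{\xi<\lambda}$ be a sequence of block sets. For a
finite $F\subseteq\lambda$ put $C_F=\bigcap_{\xi\in F}C_\xi$. A \emph{cut
of $F$} is a common cut of all $C_\xi$, $\xi\in F$. If $F=\varnothing$ then
$C_F$ contains all reals and every number is a cut of $F$.

\begin{definition}
The sequence $\vec C$ is \emph{rich} if every finite $F\subseteq\lambda$
has infinitely many cuts, and for every $i$ there are infinitely many
$n\in J_i$ with $\{n\}\in C_F$.
\end{definition}

The empty sequence is rich, and so is the union of a chain of rich
sequences. Richness is absolute.

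\section{A conditional product with many links}\label{cop}

Fix a rich sequence $\vec C$ of length $\lambda$.

\begin{definition}
Let $w\subseteq\omega$. The \emph{star forcing} $\QQ_w$ consists of all
$p=\ang{l,F,s,t}$ such that $F\subseteq\lambda$ is finite, $l$ is a cut of
$F$, $s\subseteq l$, and $t=\ang{t_i}_{i\in d}$ is a family of subsets of
$l$, indexed by a finite set $d\subseteq w$, with
\[
s\sd t_i\subseteq J_i\quad\text{for all }i\in d.
\]
The sets $s$ and $t_i$ are the \emph{stems} of $p$, and the elements of $d$
are its \emph{satellites}. A condition $p'=\ang{l',F',s',t'}$ extends $p$,
written $p'\le p$, if $l'\ge l$, $F'\supseteq F$, $d'\supseteq d$, and for
each stem $u$ of $p$ the corresponding stem $u'$ of $p'$ satisfies
\[
u'\cap l=u\quad\text{and}\quad u'\setminus l\in C_F .
\]
\end{definition}

This order is transitive by \eqref{glue}. A stem $u$ stands for the closed
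set $\{u\cup(x\setminus l):x\in C_F\}$. The sets attached to $s$ and $t_i$
differ by a finite flip inside $J_i$, so $\QQ_{\{i\}}$ is a conditional
product in the sense of \cite{gkl}.

There are three elementary ways to extend $p$.
\begin{itemize}
\item \emph{Padding}: keep the stems, enlarge $F$, and replace $l$ by any
cut $l'\ge l$ of the new set.
\item \emph{Adding a satellite} $i\in w\setminus d$: put $t_i=s$.
\item \emph{Raising at} $n$, where $n\ge l$ and $\{n\}\in C_F$: pad beyond
$n$ and add $n$ to all stems. If $n\in J_i$ and $i\in d$, we may instead
add $n$ to $t_i$ alone.
\end{itemize}
By padding, finitely many conditions with the same $s,t$ have a common
extension. Hence $\QQ_w$ is $\sigma$-centered in every model containing
$\vec C$ and $w$.

A generic filter yields the \emph{center} $x=\bigcup s$ and the reals
$y_i=\bigcup t_i$, $i\in w$. We call them the \emph{reals of the star}.
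Let $\CC$ be Cohen forcing. All products and iterations below have finite
support, and their conditions are finite partial functions.

\begin{lemma}\label{gen}
The following holds in any extension by a product of copies of\/ $\CC$ and
$\QQ_\omega$.
\begin{enumerate}
\item[(a)] Every real of a star belongs to $[C_\xi]$ for all $\xi<\lambda$.
It is co-infinite and has infinite intersection with every column.
\item[(b)] Within one star, $x\sd y_i$ is an infinite subset of $J_i$.
\item[(c)] Reals of different stars differ at infinitely many points of
every column.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If a condition with $\xi\in F$ has a stem for the real $y$, it forces
$y\setminus l\in C_\xi$. The other two claims follow by padding, and by
raising all stems at a large point of the given column.

(b) Raise $t_i$ alone at a large point of $J_i$.

(c) Raise all stems of one star at a large point $n$ of the column, and pad
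the other star beyond $n$.
\end{proof}

\section{Real names}\label{nam}

Consider the product of one copy of $\CC$ and $\omega$ copies of
$\QQ_\omega$. A condition $p$ is \emph{level} if it mentions at least one
star, and all the stars that it mentions have the same $l=l_p$ and $F=F_p$.
By padding, the level conditions form a dense set $\KK(\vec C)$.

The reals of all the stars are indexed by a countable set $I$. We denote
them by $x_a$, $a\in I$. If $p\in\KK(\vec C)$, then $|p|\subseteq I$ is the
finite set of indices for which $p$ has a stem, and $p_a$ is that stem. It
is convenient to include in $I$, and in every $|p|$, one extra index
$\circ$ with $p_\circ=x_\circ=\varnothing$.

If a rich sequence $\vec C'$ end-extends $\vec C$, then
$\KK(\vec C)\subseteq\KK(\vec C')$. Two conditions of $\KK(\vec C)$ that
are compatible in $\KK(\vec C')$ are compatible in $\KK(\vec C)$: delete
the new ordinals from the set $F$ of a common extension.

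\begin{definition}
A \emph{real name} over $\KK(\vec C)$ is a system
$\tau=\ang{\tau^i_n}_{n<\omega,\,i<2}$ of subsets of $\KK(\vec C)$ such
that each $\tau_n^0\cup\tau^1_n$ is pre-dense, and conditions in $\tau^0_n$
are incompatible with those in $\tau^1_n$. A condition, possibly in a
larger forcing $\KK(\vec C')$, \emph{directly forces} $\tau(n)=i$ if it
extends an element of $\tau^i_n$.

For $a\in I$ and $m<\omega$, let $\Delta(\tau,a,m)$ be the set of all
$p\in\KK(\vec C)$ such that $a\in|p|$ and $p$ directly forces
$\tau(n)=1-p_a(n)$ for some $n\in[m,l_p)$. These sets are open. We call
$\tau$ \emph{alien} if all of them are dense.

Given a block set with cuts $l_k$ and blocks $B_k$, we say that $p$
\emph{drives $\tau$ out of $B_k$} if for each $b\in B_k$ there is
$n\in[l_k,l_{k+1})$ such that $p$ directly forces $\tau(n)=1-b(n)$.
\end{definition}

\section{Extending a rich sequence}\label{jex}

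\begin{lemma}\label{step}
Let $\vec C$ be a rich sequence of countable length $\lambda$, and let
$\mathcal H$ be a countable set. There is a block set $C_\lambda$, with
blocks $B_k$, such that $\vec C'=\vec C^\frown C_\lambda$ is rich and:
\begin{enumerate}
\item[(a)] every $D\in\mathcal H$ that is a pre-dense subset of\/
$\KK(\vec C)$ is pre-dense in $\KK(\vec C')$;
\item[(b)] if $\tau\in\mathcal H$ is an alien name over $\KK(\vec C)$ and
$m<\omega$, then the set $D(\tau,m)$ of all conditions in $\KK(\vec C')$
that drive $\tau$ out of some $B_k$, $k\ge m$, is dense.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{task} is a number $i$, or a pair $\ang{p,D}$ or $\ang{p,\tau}$,
where $p\in\KK(\vec C)$ and $D$, $\tau$ are as in (a), (b). List the tasks
in type $\omega$ so that each occurs infinitely often. We define the cuts
$l_k$, the blocks $B_k$, and an increasing sequence of finite sets $F_k$
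with union $\lambda$, such that $l_k$ is a cut of $F_k$. Start with $l_0=0$
and $F_0=\varnothing$. Given $l_k$ and $F_k$, consider the $k$th task.

\emph{Case 1}: the task is a pair whose first term $p$ satisfies
$l_p\le l_k$ and $F_p\subseteq F_k$. Pad $p$ to the condition $p'$ with
$l_{p'}=l_k$ and $F_{p'}=F_k$. Choose $q\le p'$ in $\KK(\vec C)$ which
extends an element of $D$, respectively, belongs to $\Delta(\tau,a,l_k)$
for all $a\in|p|$. After further padding, $l_q>l_k$, and $F_q$ contains the
$k$th element of $\lambda$ in a fixed enumeration (if there is one). Put
\[
l_{k+1}=l_q,\qquad F_{k+1}=F_q,\qquad B_k=\{q_a\setminus l_k:a\in|p|\}.
\]
The index $\circ$ ensures $\varnothing\in B_k$. If the task is
$\ang{p,\tau}$, then $q$ drives $\tau$ out of $B_k$.

\emph{Case 2}: otherwise. Let $i$ be the task if it is a number, and let
$i=0$ if not. Choose $n\in J_i\setminus l_k$ with $\{n\}\in C_{F_k}$.
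Obtain $F_{k+1}$ by adding the $k$th element of $\lambda$ to $F_k$, take a
cut $l_{k+1}>n$ of $F_{k+1}$, and put $B_k=\{\varnothing,\{n\}\}$.

Every finite $F\subseteq\lambda$ is contained in almost all $F_k$. So
almost all $l_k$ are cuts of $F\cup\{\lambda\}$, and Case~2 supplies the
singletons needed for $\vec C'$ to be rich.

To check (a) and (b), let $r\in\KK(\vec C')$. By padding, assume that
$\lambda\in F_r$. Deleting $\lambda$ from $F_r$ gives a condition
$p\in\KK(\vec C)$. Take $k\ge m$ such that $l_p\le l_k$, $F_p\subseteq F_k$,
and the $k$th task is $\ang{p,D}$, respectively $\ang{p,\tau}$. Let $q$ be
the condition chosen at that step. As $l_q$ is a cut of $C_\lambda$, adding
$\lambda$ to $F_q$ gives a condition $q^+\le q$ in $\KK(\vec C')$. For
$a\in|p|$, the stem $q_a$ has no points in $[l_p,l_k)$, and therefore
\[
q_a\setminus l_p=q_a\setminus l_k\in B_k\subseteq C_\lambda .
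\]
Together with $q\le p$, this gives $q^+\le r$. Finally, $q^+$ extends an
element of $D$, respectively, belongs to $D(\tau,m)$.
\end{proof}

\section{A Jensen sequence}\label{jfor}

In this section and the next, the ground model satisfies CH, and
$\ang{h_\xi}_{\xi<\omega_1}$ is a fixed enumeration of $\HC$, the set of
hereditarily countable sets. In $\rL$ we take the canonical enumeration.

\begin{definition}\label{seq}
Define $\vec C=\ang{C_\lambda}_{\lambda<\omega_1}$ by recursion. Let
$\mathcal H_\lambda$ consist of all $h_\xi$, $\xi<\lambda$, and of all sets
$D(\tau,m)$ produced at the earlier steps. Let $C_\lambda$ be the first
block set in the enumeration that satisfies Lemma~\ref{step} for
$\vec C\res\lambda$ and $\mathcal H_\lambda$.

From now on $\QQ_w$ refers to this sequence. Put
$\KK_\lambda=\KK(\vec C\res\lambda)$ and $\KK=\KK(\vec C)$. In any
extension of the ground model, let
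\[
X=\bigcap_{\lambda<\omega_1}[C_\lambda].
\]
\end{definition}

The sets $\mathcal H_\lambda$ increase, and the forcings $\KK_\lambda$ are
continuous at limits. Induction with Lemma~\ref{step}(a) therefore shows:
\begin{equation}\label{pre}
\text{if $D\in\mathcal H_\lambda$ is pre-dense in $\KK_\lambda$, then $D$
is pre-dense in $\KK$.}
\end{equation}

\begin{proposition}\label{def}
Consider an extension of the ground model with the same $\omega_1$, in
which $\ang{h_\xi}_{\xi<\omega_1}$ is definable over $\HC$ without
parameters. Then $X$ is analytical in this extension. This applies to every
CCC extension of\/ $\rL$.
\end{proposition}

\begin{proof}
The recursion in Definition~\ref{seq} is first-order over the ground
model's $\HC$ with its enumeration.
\end{proof}

\begin{theorem}[compare \cite{jen,kl,gkl}]\label{only}
Consider an extension by a product of infinitely many copies of\/ $\CC$ and
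infinitely many copies of\/ $\QQ_\omega$. In it, $X$ consists of the finite
sets and the $\Eo$ classes of the reals of the stars.
\end{theorem}

\begin{proof}
All these reals belong to $X$, by Lemma~\ref{gen}(a) and because
$\varnothing\in C_\lambda$. For the converse, note that the product is CCC.
So every real lies in the extension by a countable subproduct, which we may
take to be equivalent to $\KK$. It is thus enough to consider a real $y$ in
a $\KK$-generic extension such that $y\notin[x_a]$ for all $a\in I$, and to
show that $y\notin X$.

The real $\omega$ belongs to no $[x_a]$. Mixing with its name, we find a
name for $y$ which is forced by \emph{every} condition to lie outside all
$[x_a]$. By CCC it can be given as a real name $\tau$ with countable sets
$\tau^i_n$. This name is alien over $\KK$. Choose a countable pre-dense
subset of each $\Delta(\tau,a,m)$.

For all large $\lambda<\omega_1$, these subsets and the sets $\tau^i_n$ are
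contained in $\KK_\lambda$, and $\tau\in\mathcal H_\lambda$. Fix such a
$\lambda$. Compatibility is absolute between $\KK_\lambda$ and $\KK$, so
$\tau$ is an alien name over $\KK_\lambda$. By Lemma~\ref{step}(b), each
set $D(\tau,m)$ produced at step $\lambda$ is dense in $\KK_{\lambda+1}$.
It belongs to $\mathcal H_{\lambda+1}$, so it is pre-dense in $\KK$ by
\eqref{pre}. Hence the generic filter meets all these sets. It follows that
$y\cap[l_k,l_{k+1})\notin B_k$ for infinitely many blocks $B_k$ of
$C_\lambda$, that is, $y\notin[C_\lambda]$.
\end{proof}

\section{Coding by stars}\label{cod}

For reals $x$ and $u$, put
\begin{align*}
\link(x)&=\{i:\text{$x\sd y$ is an infinite subset of $J_i$ for some
$y\in X$}\},\\
\widehat u&=\{2n:n\in u\}\cup\{2n+1:n\notin u\}.
\end{align*}
Say that $u$ is \emph{coded} if $\link(x)=\widehat u$ for some $x\in X$.
If $X$ is analytical, then so is the set of coded reals.

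A \emph{coding iteration} is a finite support iteration in which each
iterand is either $\CC$ or $\QQ_{\dot w_\gamma}$. Here $\dot w_\gamma$ is a
name, for the iteration below $\gamma$, of a subset of $\omega$. The kind
of the iterand depends only on $\gamma$, and both kinds occur infinitely
often. Every coding iteration is CCC.

\begin{theorem}\label{code}
In an extension by a coding iteration, a real $u$ is coded iff\/
$\widehat u=w_\gamma$ for one of the star iterands.
\end{theorem}

\begin{proof}
Let $\PP^*$ be the product that has $\CC$ at the Cohen coordinates and
$\QQ_\omega$ at the star coordinates. The conditions of the iterands are
finite objects of the ground model. Hence the iteration has a dense subset
$\PP\subseteq\PP^*$, consisting of those $p$ such that, at each star
coordinate $\gamma\in\dom p$, the condition $p\res\gamma$ forces all
satellites of $p(\gamma)$ into $\dot w_\gamma$.

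Call $r\in\PP$ a \emph{trace} of $p^*\in\PP^*$ if $\dom p^*\subseteq\dom r$
and the following holds for all $\gamma\in\dom p^*$. At a Cohen coordinate,
$r(\gamma)\le p^*(\gamma)$. At a star coordinate, $r\res\gamma$ decides
``$i\in\dot w_\gamma$'' for each satellite $i$ of $p^*(\gamma)$, and
$r(\gamma)$ extends the condition obtained from $p^*(\gamma)$ by deleting
the satellites decided negatively. Traces have four properties.

(1) Every extension in $\PP$ of a trace of $p^*$ is a trace of $p^*$. This
is immediate.

(2) Every $p^*$ has a trace. Argue by induction on $\gamma=\max\dom p^*$.
Take a trace of $p^*\res\gamma$ supported below $\gamma$, extend it below
$\gamma$ to make the required decisions, and append $p^*(\gamma)$ without
the rejected satellites.

(3) A trace $r$ of $p^*$ is compatible with $p^*$ in $\PP^*$. Indeed, let
$p^*(\gamma)=\ang{l,F,s,t}$ and $r(\gamma)=\ang{l',F',s',t'}$. A deleted
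satellite $i$ does not occur in $r(\gamma)$. Restore it with the stem
$t_i\cup(s'\setminus l)$. The result extends both $r(\gamma)$ and
$p^*(\gamma)$.

(4) If $p\in\PP$ and $p^*\le p$, then every trace $r$ of $p^*$ extends $p$.
Indeed, if $r\res\gamma\le p\res\gamma$, then no satellite of $p(\gamma)$
is deleted, so $r(\gamma)\le p(\gamma)$. Now use induction on $\gamma$.

By (1)--(4), $\PP$ is a complete suborder of $\PP^*$. So we may assume that
the $\PP$-generic filter is $G=G^*\cap\PP$, where $G^*$ is $\PP^*$-generic.
The reals of the star $\gamma$ in the sense of $G$ are then the center and
the reals $y_i$, $i\in w_\gamma$, of the star $\gamma$ in the sense of
$G^*$.

\emph{We claim that the remaining reals $y_i$, $i\notin w_\gamma$, do not
belong to the extension by $G$.} Otherwise some $p^*$ forces
$\dot y_i=\sigma$, where $\sigma$ is a $\PP$-name. We may assume that $i$
is a satellite of $p^*(\gamma)=\ang{l,F,s,t}$, and that $p^*$ extends a
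condition $p\in\PP$, supported below $\gamma$, which forces
$i\notin\dot w_\gamma$. Take $n\in J_i\setminus l$ with $\{n\}\in C_F$.
Obtain $p_0^*$ by padding $p^*(\gamma)$ beyond $n$, and obtain $p^*_1$ from
$p_0^*$ by adding $n$ to $t_i$. By (4), the satellite $i$ is deleted for
every trace of $p^*_0$, so every trace of $p_0^*$ is a trace of $p_1^*$.
By (1) and (2), some such trace decides ``$n\in\sigma$''. By (3) it is
compatible with both $p^*_0$ and $p^*_1$, which force opposite answers.
This proves the claim.

Membership in $X$ is absolute. By Theorem~\ref{only} and the claim, the set
$X$ of the extension by $G$ consists of the finite sets and the classes of
the reals of the stars $\QQ_{w_\gamma}$. Now Lemma~\ref{gen} computes
$\link(x)$ for each $x\in X$. It equals $w_\gamma$ if $x$ is
$\Eo$-equivalent to the center of the star $\gamma$. It equals $\{i\}$ if
$x$ is $\Eo$-equivalent to some $y_i$, and it is empty if $x$ is finite.
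Since $\widehat u$ is infinite, the theorem follows.
\end{proof}

To \emph{code a set $U$ of reals} is to force with the product
$\prod_{u\in U}\QQ_{\widehat u}$. This forcing is defined from $U$ and
$\vec C$ alone. Once $U$ is wellordered, it becomes a segment of a coding
iteration. The same is true of a product of copies of $\CC$ over any index
set.

\section{The model}\label{mod}

The ground model is now $\rL$. We identify finite tuples of reals with
reals in a fixed recursive way.

\begin{definition}\label{iter}
We force with a finite support iteration of $\omega_2$ stages. Let
$\rL[G_\beta]$ be the model reached before stage $\beta$, and let $R_\beta$
be its set of reals. Let $\mathcal A_\beta$ be the family of all sets of
reals in $\rL_{\beta+1}(\RR)$, as computed in $\rL[G_\beta]$. Stage $\beta$
has three steps.
\begin{enumerate}
\item For each $A\in\mathcal A_\beta$ add a Cohen real $c^\beta_A$, the
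\emph{label} of $A$. Call $e_\beta=c^\beta_\varnothing$ the \emph{tag} of
the stage.
\item Code the set of all triples $\ang{e_\beta,c^\beta_A,x}$, where
$x\in A\in\mathcal A_\beta$.
\item Add $\aleph_1$ Cohen reals.
\end{enumerate}
The final model is $\rL[G]$.
\end{definition}

By induction, each $\rL[G_\beta]$, $\beta<\omega_2$, is an extension by a
CCC forcing of size at most $\aleph_1$. So it satisfies CH, and each step
is a product of exactly $\aleph_1$ factors. Thus the whole iteration, and
its part below any stage $\beta>0$, is equivalent to a coding iteration.
By CCC, every real belongs to some $R_\beta$, and
$R_\alpha=\bigcup_{\beta<\alpha}R_\beta$ whenever $\alpha$ has cofinality
$\omega_1$.

\emph{For the rest of this section we argue in $\rL[G]$.} Let $U$ be the
set of coded triples. It is analytical by Proposition~\ref{def}. By
Theorem~\ref{code} it consists exactly of the triples listed in the second
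steps. All labels are pairwise distinct. Hence the tags are the first terms
of the triples in $U$, and
\begin{equation}\label{read}
R_\beta=\{x:\exists c\ \ang{e_\beta,c,x}\in U\},\qquad
A=\{x:\ang{e_\beta,c^\beta_A,x}\in U\}\quad(A\in\mathcal A_\beta).
\end{equation}
Moreover, $\alpha<\beta$ iff $R_\alpha\subsetneq R_\beta$. So the order of
the stages induces an analytical wellordering of the tags.

\begin{lemma}\label{catch}
If $K\in\rL(\RR)$ is a nonempty set of reals, then there are
$\alpha,\beta<\omega_2$ such that
$\varnothing\ne K\cap R_\alpha\in\mathcal A_\beta$.
\end{lemma}

\begin{proof}
Take a limit ordinal $\theta$ with $K\in\rL_\theta(\RR)$. Build increasing
sequences of ordinals $\alpha_\eta<\omega_2$ and of elementary submodels
$N_\eta\prec\rL_\theta(\RR)$ of size $\aleph_1$, for $\eta<\omega_1$, so
that $K\in N_0$ and
\[
R_{\alpha_\eta}\subseteq N_\eta\cap\RR\subseteq R_{\alpha_{\eta+1}}.
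\]
Let $N=\bigcup_\eta N_\eta$ and $\alpha=\sup_\eta\alpha_\eta$. Then
$N\cap\RR=R_\alpha$. By condensation, $N$ collapses to
$\rL_{\bar\theta}(R_\alpha)$ for some $\bar\theta<\omega_2$. The image of
$K$ is $K\cap R_\alpha$, which is nonempty by elementarity.

Let $\alpha<\beta<\omega_2$. By Theorem~\ref{code}, applied to the
iteration below stage $\beta$, the first formula of \eqref{read} defines
$R_\alpha$ in $\rL[G_\beta]$ as well. So $R_\alpha$ is a projective set
there. If in addition $\beta=\omega\cdot\beta>\bar\theta$, it follows that
$\rL_{\bar\theta}(R_\alpha)$ is contained in the level $\rL_\beta(\RR)$ of
$\rL[G_\beta]$. Then $K\cap R_\alpha\in\mathcal A_\beta$.
\end{proof}

For $K$ as in the lemma, take the lexicographically least such pair
$\ang{\alpha,\beta}$ and put
\[
\ell(K)=c^\beta_{K\cap R_\alpha}.
\]

\begin{lemma}\label{label}
If $\ell(K)=\ell(K')$, then $K\cap K'\ne\varnothing$. The relation
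$c=\ell(K)$ is expressible by a parameter-free formula of second order
arithmetic with a predicate for $K$.
\end{lemma}

\begin{proof}
A label determines the set that it labels. If $\ell(K)=\ell(K')$, this set
is nonempty and is contained in both $K$ and $K'$.

By \eqref{read}, $c=\ell(K)$ iff there are tags $e,e'$ such that
\[
\varnothing\ne K\cap\{x:\exists c'\ \ang{e,c',x}\in U\}
=\{x:\ang{e',c,x}\in U\},
\]
and no lexicographically smaller pair of tags has this property for any
$c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt}\textup{(i)}]
Put $f(x)=\ell([x]_E)$, where $[x]_E$ is the $E$-class of $x$. Distinct
classes are disjoint, so they receive distinct values by
Lemma~\ref{label}. By the same lemma, $f$ is definable in second order
arithmetic from $E$.
\end{proof}

\section{No Vitali sets and no ultrafilters}\label{nov}

Fix $\alpha<\omega_2$. Let $W_0$ be the model reached after the first two
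steps of stage $\alpha$, and let $W=\rL[G_{\alpha+1}]$. Thus $W$ is an
extension of $W_0$ by $\aleph_1$ Cohen reals.

By the factor lemma for finite support iterations, $\rL[G]$ is a generic
extension of $W$ by the iteration $\TT$ of the stages $\beta>\alpha$, as
defined in $W$. Each stage in Definition~\ref{iter} is specified by
$\beta$, the constructible sequence $\vec C$, and the model in which the
stage is performed. Its first two steps are indexed by the sets and the
triples themselves, with no wellordering chosen. Therefore \emph{$\TT$ is
ordinal definable in $W$}.

A condition $q$ in a single step is a finite partial function with values
in $\CC$ or in $\QQ_\omega$. Its \emph{shape} is the pair
$\ang{|\dom q|,\ran q}$, which belongs to $\rL$. Call $p\in\TT$
\emph{determined} if, for every step $\gamma\in\dom p$, the condition
$p\res\gamma$ decides the shape of $p(\gamma)$. The \emph{shape} of $p$ is
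then the finite function that assigns these shapes to the steps in
$\dom p$. It also belongs to $\rL$. Induction on $\max\dom p$ shows that
the determined conditions are dense.

\begin{lemma}[in $W$]\label{shape}
For every shape $S$ and every $m$ there is $N<\omega$ such that, in any
list of $N$ determined conditions of shape $S$, some $m$ terms have a
common extension.
\end{lemma}

\begin{proof}
First consider conditions in a single step, of a fixed shape with
$|\dom q|=k$. By the finite $\Delta$-system lemma \cite{er}, any
sufficiently long list of them contains $m\cdot k^k$ terms whose domains
form a $\Delta$-system. At least $m$ of these agree on the root, and their
union is a common extension. The length needed depends only on $k$ and $m$.

Now argue by induction on the size of $\dom S$; the empty shape is trivial.
Let $\gamma=\max\dom S$. Let $N'$ work for the single-step shape
$S(\gamma)$ and $m$, and let $N$ work for $S\res\gamma$ and $N'$. Among $N$
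conditions $p$ of shape $S$ there are $N'$ whose restrictions
$p\res\gamma$ have a common extension $r$ below $\gamma$. This $r$ forces
that some $m$ of the corresponding terms $p(\gamma)$ have a common
extension. Extend $r$ to decide which ones, and append a name for their
common extension.
\end{proof}

\begin{lemma}\label{hom}
Let $\varphi$ be a formula with parameters in $W_0$. Suppose that
$y\in W$ is Cohen over $W_0$ and $W\models\varphi(y)$. Then there is $n$
such that $W\models\varphi(y')$ for every $y'\in W$ that is Cohen over
$W_0$ and satisfies $y'\cap n=y\cap n$.
\end{lemma}

\begin{proof}
Any real $y'\in W$ is added by countably many of the $\aleph_1$ Cohen
coordinates, and the quotient of a countable forcing is countable. So $W$
is an extension of $W_0[y']$ by $\aleph_1$ Cohen reals. This forcing is
homogeneous, so $W\models\varphi(y')$ iff it forces $\varphi(y')$ over
$W_0[y']$. For $y$ the latter statement is true, and hence it is forced
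over $W_0$ by an initial segment of $y$.
\end{proof}

\begin{lemma}\label{two}
Let $Z\in\rL[G]$ be a set of reals defined by a formula with ordinals and a
real $a\in R_\alpha$ as parameters. Let $\dot Z$ be the $\TT$-name given by
this formula. Suppose that $y\in Z\cap W$ is Cohen over $W_0$. Then there
are $n$ and $N\ge2$ with the following property. Whenever
$y_0,\dots,y_{N-1}\in W$ are Cohen over $W_0$ and $y_j\cap n=y\cap n$ for
all $j$, some condition in $\TT$ forces $y_j,y_{j'}\in\dot Z$ for two
distinct indices $j,j'$.
\end{lemma}

\begin{proof}
Some determined condition forces $y\in\dot Z$. Let $S$ be its shape, and
let $\varphi(y')$ say that some determined condition of shape $S$ forces
$y'\in\dot Z$. Since $\TT$ is ordinal definable in $W$, the parameters of
$\varphi$ are $a$, $S$, and ordinals, all of which belong to $W_0$. Take
$n$ from Lemma~\ref{hom}, and take $N$ from Lemma~\ref{shape} for $S$ and
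$m=2$. Each $y_j$ satisfies $\varphi$, and two of the $N$ witnessing
conditions are compatible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt}\textup{(ii)}]
Suppose that there is a ROD Vitali set. The map
$g(x)=\sum_{n\in x}3^{-n}$ is injective and sends each $\Eo$ class into one
Vitali class. Let $v$ be the representative of that Vitali class, and
select in the $\Eo$ class the real $x$ for which $g(x)-v$ comes first in a
fixed enumeration of the rationals. This gives a ROD transversal of $\Eo$.

So it suffices to refute the existence of a ROD set $Z$ that is either a
transversal of $\Eo$ or a free ultrafilter. Choose $\alpha$ so that
$R_\alpha$ contains the real parameter of $Z$. Modify the definition of $Z$
so that it gives $\varnothing$ unless it gives a transversal, respectively,
a free ultrafilter. Let $z\in W$ be Cohen over $W_0$.

If $Z$ is a transversal, take $y\in Z\cap[z]$, and let $n,N$ be given by
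Lemma~\ref{two}. The reals $y_j=y\sd\{n+j\}$, $j<N$, are Cohen over $W_0$
and agree with $y$ below $n$. They are distinct and $\Eo$-equivalent. So no
condition forces two of them into $\dot Z$, a contradiction.

If $Z$ is an ultrafilter, let $y\in Z$ be $z$ or its complement, and let
$n,N$ be given by Lemma~\ref{two}. Take $h\in W$ which is a Cohen-generic
element of $N^\omega$ over $W_0$, and put
\[
y_j=(y\cap n)\cup\{k\ge n:h(k)=j\},\qquad j<N.
\]
Each $y_j$ is Cohen over $W_0$, and any two of them have finite
intersection. Again no condition forces two of them into $\dot Z$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mc}]
The $\rL(\RR)$ of $\rL[G]$ satisfies $\ZF+\DC$, and it satisfies $\PPR$ by
(i). All its elements are ROD in $\rL[G]$, so by (ii) it contains no Vitali
set and no free ultrafilter on $\omega$. A wellordering of $\RR$ would give
a Vitali set. So would a Hamel basis: omit a basis element that occurs in
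the expansion of $1$, and take the span of the others.
\end{proof}

\section{Concluding remarks}\label{konk}

(I) Magidor and V\"a\"an\"anen \cite{mv} study the inner model
$C^2(\omega)$. It is built like $\rL$, with second order logic whose
quantifiers range over the countable sets and relations of the universe.
They deduce from \cite{har} that CH can fail in $C^2(\omega)$. They
conjecture that for every $n$ this is consistent with $n$ Woodin cardinals,
assuming that the canonical model $M_n$ exists. Theorem~\ref{code} allows
us to carry their argument over to $M_n$.

We use the following known fact. The model $M_n$ satisfies CH, and the
enumeration of its $\HC$ in the order of construction is definable over
$\HC$ without parameters, both in $M_n$ and in its extensions by CCC
forcings smaller than its least Woodin cardinal. This is a consequence of
Steel's comparison theorem for $\Pi_n$-iterable mice \cite{ste}; for its
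use in generic extensions, see \cite{hof}.

\begin{corollary}
Suppose that $n\ge1$ and $M_n$ exists. Let $\kappa\ge\aleph_2$ be a regular
cardinal of $M_n$ below its least Woodin cardinal. Then $M_n$ has a CCC
extension with $n$ Woodin cardinals in which
$C^2(\omega)\models 2^{\aleph_0}\ge\kappa$.
\end{corollary}

\begin{proof}
Perform Definition~\ref{seq} in $M_n$. Add Cohen reals $r_\xi$,
$\xi<\kappa$, and then code the set of all pairs $\ang{r_\xi,r_\eta}$ with
$\xi\le\eta$. This is a coding iteration of size $\kappa$, so it preserves
the Woodin cardinals. By the fact above, Proposition~\ref{def} and
Theorem~\ref{code}, this set of pairs is analytical in the extension.

Hence the logic can express that a given sequence is an initial segment of
$\ang{r_\xi}_{\xi<\kappa}$. So the union $s$ of all initial segments that
lie in $C^2(\omega)$ belongs to $C^2(\omega)$. If $s$ had length
$\gamma<\kappa$, then $r_\gamma$ would be definable from $s$ in the logic,
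and $s^\frown r_\gamma$ would belong to $C^2(\omega)$, which is absurd.
Thus $\ang{r_\xi}_{\xi<\kappa}\in C^2(\omega)$.
\end{proof}

(II) The labels also act on sets of higher rank.

\begin{corollary}
In the $\rL(\RR)$ of\/ $\rL[G]$, every set injects into $\theta\times\RR$
for some ordinal $\theta$. In particular, every set is linearly orderable
there.
\end{corollary}

\begin{proof}
In $\rL(\RR)$, a nonempty set $Y$ is the image of some $\theta\times\RR$
under a map $g$. Given $y\in Y$, take the least $\xi$ such that the set
$K=\{x:g(\xi,x)=y\}$ is nonempty, and send $y$ to $\ang{\xi,\ell(K)}$. By
Lemma~\ref{label}, this map is injective and belongs to $\rL(\RR)$.
\end{proof}

(III) Theorem~\ref{mt} concerns partitions of the whole real line. We do
not obtain the full Partition Principle. Already for a set
$Y\subseteq\RR$, our labels inject a quotient of $Y$ into $\RR$, but they
give no injection into $Y$ itself.

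\begin{question}
Does the full Partition Principle imply that there is a Vitali set, or a
free ultrafilter on $\omega$?
\end{question}

By Corollary~\ref{mc}, a proof of either implication would have to use more
than $\DC$ and the instances of the principle with domain $\RR$.

\end{document}
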